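\documentclass[letterpaper]{amsart}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newlist{enumroman}{enumerate}{1}
\setlist[enumroman]{font=\normalfont,label=(\roman*),leftmargin=0.3in}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\Fp{\mathbb F_{p}}
\def\T{\mathbb T}
\def\Sph{\mathbb S}
\def\cA{\mathcal A}
\def\cT{\mathcal T}
\def\mm{\mathfrak m}
\def\pp{\mathfrak p}
\def\EE{\mathbf E}
\def\RR{\mathbf R}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Loop space homology and free actions]{Loop space homology and\\free actions on products of spheres}
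\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rank conjecture predicts that $(\Z/p)^{r}$ can act freely on a product of $k$ spheres only if $r\le k$. We prove it if all spheres have dimension at least $4p^{k}$, and also for spheres of arbitrary dimensions if $p$ exceeds an explicit bound depending only on~$k$. The first case follows from a general result: if $(\Z/p)^{r}$ acts freely on a sufficiently connected finite complex~$X$, then the mod~$p$ homology of~$\Omega X$ grows at least like a polynomial ring in $r$ variables.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, and let $G=(\Z/p)^{r}$ with $r\ge1$. By a \emph{free $G$-complex} we mean a non-empty, finite-dimensional free $G$-CW complex~$X$. Its orbit space is equivalent to a twisted Cartesian product~$BG\times_{\tau}X$. Franz~\cite{Franz1} has shown that Szczarba's chain models for loop spaces and twisted Cartesian products respect diagonals, and for the cobar construction he has given a geometric proof in~\cite{Franz2}, following Minichiello--Rivera--Zeinalian. One reason to want multiplicative models is the problem of bounding $r$ in terms of~$X$, compare~\cite{RS}. The oldest form of this problem, going back to Conner~\cite{Conner}, is the \emph{rank conjecture}:
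\begin{equation}
  X\simeq S^{n_{1}}\times\dots\times S^{n_{k}} \quad\Longrightarrow\quad r\le k.
\end{equation}

The conjecture holds for $k\le2$ by work of Smith and Heller~\cite{Heller}. For spheres of equal dimension it was proved by Carlsson~\cite{Carlsson1} and Adem--Browder~\cite{AB}, up to three dimensions at the prime~$2$. For odd~$p$ and unequal dimensions we know of two general results. Okutan--Yal\c c\i n~\cite{OY} treat the case where the~$n_{i}$ are large compared to their differences, and Hanke~\cite{Hanke} the case $p>3(n_{1}+\dots+n_{k})$. We remove the condition on the differences from the first result and the dependence on the dimensions from the second.

\begin{theorem}\label{thm:intro}
Let $X$ be a free $G$-complex homotopy equivalent to $S^{n_{1}}\times\dots\times S^{n_{k}}$, where $k\ge1$ and all $n_{i}\ge1$. Then $r\le k$ in each of the following cases:
\begin{enumroman}
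\item $n_{i}\ge 4p^{k}$ for all~$i$,
\item $p\ge(k+3)^{k/2+2}$.
\end{enumroman}
\end{theorem}

Nothing is assumed about the action on homology. Theorem~\ref{thm:main} below is somewhat sharper.

Part~(i) is a consequence of a statement that does not mention spheres. It says that a free action forces the loop space of~$X$, or equivalently the cobar construction of~$C(X)$, to have a lot of homology.

\begin{theorem}\label{thm:growth}
Let $X$ be a free $G$-complex having the homotopy type of a finite complex. Assume that $X$ is $c$-connected for some $c>2(1+p+\dots+p^{r-1})$. Then there is an $\varepsilon>0$ such that
\begin{equation*}
  \sum_{n\le a}\dim H_{n}(\Omega X;\Fp)\ge\varepsilon\,a^{r}\qquad\text{for all $a\ge0$.}
\end{equation*}
\end{theorem}

We do not prove the rank conjecture in full. The case left open is that of an odd prime below the bound in~(ii) together with a sphere of dimension below the bound in~(i). There we only obtain an estimate that is linear in~$k$.

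\begin{proposition}\label{thm:exp}
Every free $G$-complex~$X$ satisfies $\dim H^{*}(X;\Fp)\ge p^{r/(p-1)}$. In particular, $r\le k(p-1)/\log_{2}p$ if $X$ is equivalent to a product of $k$ spheres.
\end{proposition}

For $p=2$ this is Carlsson's conjecture~\cite{Carlsson2}. As far as we know, that case was settled by VandeBogert~\cite{VdB} by applying the Tate construction to the tensor square of a complex. We cite this preprint from memory and claim no novelty for~$p=2$. The comparison of a complex with its tensor square is due to Walker~\cite{Walker}. We include a short topological proof valid for all primes in Section~\ref{sec:cyclic}.

The proof of Theorem~\ref{thm:growth} occupies Sections~\ref{sec:loop} to~\ref{sec:growth}. It starts from Goodwillie's theorem~\cite{Goodwillie} that the localized $S^{1}$-equivariant rational cohomology of the free loop space of a simply connected space is that of a point. An integral version holds in a range of degrees and up to a factor~$j!$. Such a factor annihilates the reduced cohomology of~$G$. In Morava $E$-theory of height~$r$, however, the cohomology of~$G$ has an $r$-dimensional regular quotient in which $p$ vanishes only to the order~$p^{r}-1$. If $X$ is highly connected, then the range grows faster than the order of~$j!$. To count dimensions we twist Morava $K$-theory so that it detects this quotient. This is the blue-shift phenomenon studied in~\cite{BHNNNS}.

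Part~(ii) of Theorem~\ref{thm:intro} is prepared in Sections~\ref{sec:comm} and~\ref{sec:model}. Like Hanke, we imitate the rational argument of Allday--Halperin~\cite{AH} by means of partially commutative cochains. The new point is that the number of factors in the products we need can be bounded in terms of~$k$ alone.

\section{Preliminaries}

\subsection{Betti numbers}

Cohomology is taken with coefficients in~$\Fp$ unless stated otherwise. We write $b_{n}(Y)=\dim H^{n}(Y)$, and $b_{\le a}(Y)$ and $b(Y)$ for the sums over $n\le a$ and over all~$n$.

\begin{lemma}\label{thm:serre}
Let $F\to Y\to B$ be a fibration such that $H^{*}(F)$ is of finite type and the monodromy on it factors through a finite $p$-group. Then $b_{n}(Y)\le\sum_{i}b_{i}(B)\,b_{n-i}(F)$.
\end{lemma}

\begin{proof}
Each local system~$H^{n}(F)$ has a filtration with trivial quotients. Now use the Serre spectral sequence.
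\end{proof}

For a free $G$-complex~$X$, the Borel construction~$X_{G}$ is equivalent to~$X/G$. Hence $0<b(X/G)<\infty$ whenever $b(X)<\infty$.

\subsection{Spectra with a group action}

Let $\T$ be the circle group and $\Gamma=G\times\T$. A \emph{$\Gamma$-spectrum} is a functor from~$B\Gamma$ to the $\infty$-category of spectra. We write $Y_{+}$ for the suspension spectrum of a $\Gamma$-space~$Y$ with a disjoint base point, and $\Sph$ for the sphere spectrum. A spectrum is $a$-connected if its homotopy vanishes in degrees~$\le a$. For a complex representation~$V$, both the inclusion $\Sph\to S^{V}$ and its dual $S^{-V}\to\Sph$ are called \emph{Euler maps}.

Let $\chi_{0}$ be the standard character of~$\T$ and $\chi_{1},\dots,\chi_{r}$ a basis for the characters of~$G$. We regard them as characters of~$\Gamma$ and set
\begin{equation}
  V_{j}=\chi_{0}\oplus\chi_{0}^{2}\oplus\dots\oplus\chi_{0}^{j}.
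\end{equation}

\subsection{Level structures}

Let $E$ be the Morava $E$-theory of a formal group of height~$r$ over~$\Fp$. It is an even periodic $E_{\infty}$-ring~\cite{GH} with $E_{0}=\Z_{p}[[u_{1},\dots,u_{r-1}]]$. If $t_{i}$ denotes the Euler class of~$\chi_{i}$ in degree~$0$, then
\begin{equation}
  E^{0}(BG)=E_{0}[[t_{1},\dots,t_{r}]]\bigm/\bigl([p](t_{1}),\dots,[p](t_{r})\bigr)
\end{equation}
is a Hopf algebra that is finite and free over~$E_{0}$. Moreover,
\begin{equation}
  R=E^{0}(B\Gamma)=E^{0}(BG)[[t_{0}]],
\end{equation}
and the odd cohomology vanishes, see~\cite[Sec.~5]{HKR}. The Euler class of~$V_{j}$ is $e_{j}=\prod_{i=1}^{j}[i](t_{0})$.

We need the following theorem of Drinfeld \cite[Prop.~4.3]{Drinfeld}, see also~\cite{Strickland}. The quotient~$D_{0}$ of~$E^{0}(BG)$ classifying full level-$p$ structures is a regular local ring of dimension~$r$ with residue field~$\Fp$ and regular parameters $t_{1},\dots,t_{r}$. Over~$D_{0}$ one has
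\begin{equation}\label{eq:p-series}
  [p](x)=\text{unit}\cdot\prod_{\lambda\in\Fp^{r}}(x-t_{\lambda}),
\end{equation}
where $t_{\lambda}$ is the formal sum of the~$[\lambda_{i}](t_{i})$.

The ring $D=D_{0}[[t_{0}]]$ is a regular quotient of~$R$ of dimension~$r+1$, with maximal ideal $\mm=(t_{0},\dots,t_{r})$. For $f\in R$ we write $\ord f$ for the $\mm$-adic order of its image in~$D$. This order is additive on products. We also set
\begin{equation}
  \pp=\ker(R\to D)\qquad\text{and}\qquad N=1+p+\dots+p^{r-1}.
\end{equation}

\begin{lemma}\label{thm:level}\leavevmode
\begin{enumroman}
\item There is an $\eta\in R\smallsetminus\pp$ with $\eta\,\pp=0$.
\item There are $\varphi_{1},\dots,\varphi_{r}\in\pp$ that restrict to $p,u_{1},\dots,u_{r-1}\in E_{0}$.
\item $\ord e_{j}\le(1+N)\,j$ for all~$j\ge0$.
\end{enumroman}
\end{lemma}

\begin{proof}
The ring~$E^{0}(BG)$ is reduced because it embeds into a finite commutative Hopf algebra over a field of characteristic~$0$. Its quotient~$D_{0}$ is a domain of the same dimension, hence defined by a minimal prime. Any element lying in all other minimal primes but not in this one can serve as~$\eta$.

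The ideal $\pp+(t_{0},\dots,t_{r})$ is maximal. So $\pp$ maps onto the maximal ideal of $E_{0}=R/(t_{0},\dots,t_{r})$, which gives~(ii).

If $x\in t_{0}D$ and $\lambda\ne0$, then $x-t_{\lambda}$ has order~$1$. By~\eqref{eq:p-series} this implies $\ord[p](x)=\ord x+p^{r}-1$. If $i$ is prime to~$p$, then $[i](x)$ is a unit multiple of~$x$. Therefore $\ord e_{j}=j+(p^{r}-1)\,v_{p}(j!)$, and $v_{p}(j!)\le j/(p-1)$.
\end{proof}

\section{Cyclic powers}\label{sec:cyclic}

\begin{proof}[Proof of Proposition~\ref{thm:exp}]
We may assume that $b(X)$ is finite and that $X$ is a finite-dimensional free $G$-simplicial set. Let $Y=X^{p}/G$ be the quotient by the diagonal action. The first projection $Y\to X/G$ is a bundle with fibre~$X^{p-1}$ and structure group~$G$. Hence $b(Y)\le b(X/G)\,b(X)^{p-1}$ by Lemma~\ref{thm:serre}.

The cyclic group~$C_{p}$ acts on~$Y$ by permuting the factors. The fixed simplices are those of the form $[x,gx,\dots,g^{p-1}x]$ with $g\in G$. Since $G$ is abelian and acts freely, $g$ is determined by the simplex. Thus $Y^{C_{p}}$ consists of $p^{r}$ copies of~$X/G$. The Smith inequality $b(Y^{C_{p}})\le b(Y)$ now reads
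\begin{equation}
  p^{r}\,b(X/G)\le b(X/G)\,b(X)^{p-1},
\end{equation}
and we can cancel $b(X/G)$.
\end{proof}

\section{The free loop space}\label{sec:loop}

In this section $X$ is a $c$-connected $G$-space, $c\ge1$, having the homotopy type of a finite complex. Its free loop space~$LX$ is a $\Gamma$-space.

\begin{proposition}\label{thm:approx}
For any $j\ge0$ the collapse map factors as $LX_{+}\to T_{j}\to\Sph$ through a $\Gamma$-spectrum~$T_{j}$ such that
\begin{enumroman}
\item the cofibre of $LX_{+}\to T_{j}$ is $jc$-connected,
\item the Euler map $S^{-V_{j}}\to\Sph$ lifts to~$T_{j}$.
\end{enumroman}
\end{proposition}

\begin{proof}
The Spanier--Whitehead dual~$A$ of~$X_{+}$ is an $E_{\infty}$-ring with $G$-action. Let $\bar A$ be the cofibre of its unit. By pulling back along the monoid map $(\mathbb N,+)\to(\{0,1\},\max)$, we turn the unit into an increasingly filtered $E_{\infty}$-ring $\Sph\to A=A=\cdots$. The associated graded ring is concentrated in weights $0$ and~$1$, so it is the trivial square-zero extension $\Sph\oplus\bar A$.

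The cyclic bar construction commutes with passage to the colimit and to the associated graded object. Hence $\THH(A)$ has an exhaustive filtration $\Sph=F_{0}\to F_{1}\to\cdots$ by $\Gamma$-spectra, whose quotients are the weight pieces of $\THH(\Sph\oplus\bar A)$. These are well known to be
\begin{equation}\label{eq:layers}
  F_{i}/F_{i-1}\simeq\T_{+}\wedge_{hC_{i}}\Sigma^{-1}(\Sigma\bar A)^{\wedge i}\qquad(i\ge1),
\end{equation}
see for instance \cite[Sec.~4.5]{Raskin}. (The part of weight~$i$ of the cyclic object is generated by the summand~$\bar A^{\wedge i}$ in simplicial degree~$i-1$, all of whose faces vanish.) The equivalence is natural in~$\bar A$ and therefore $G$-equivariant.

Each $F_{j}$ is a finite spectrum. Let $T_{j}$ be its dual. The canonical $\Gamma$-equivariant ring map from~$\THH(A)$ to the dual of~$LX_{+}$ gives the factorization $LX_{+}\to T_{j}\to\Sph$.

Let $\F$ be a field. By the Eilenberg--Moore theorem, $H\F\wedge\THH(A)\to C^{*}(LX;\F)$ is an equivalence. Since $H\F\wedge\bar A$ lives in cohomological degrees~$\ge c+1$, the smash product of~$H\F$ with~\eqref{eq:layers} lives in cohomological degrees~$\ge ic$. The cofibre of $LX_{+}\to T_{j}$ therefore has no $\F$-cohomology in degrees~$\le(j+1)c$. It is bounded below and $\F$ is arbitrary, so (i) follows.

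We show by induction that the Euler map $\Sph\to S^{V_{j}}$ extends to a map $\rho_{j}\colon F_{j}\to S^{V_{j}}$. Given $\rho_{j-1}$, it is enough that the composite
\begin{equation}
  \Sigma^{-1}(F_{j}/F_{j-1})\longrightarrow F_{j-1}\xrightarrow{\rho_{j-1}}S^{V_{j-1}}\longrightarrow S^{V_{j}}
\end{equation}
be null. Its source is induced from~$G\times C_{j}$ by~\eqref{eq:layers}. The last map is null as a map of $(G\times C_{j})$-spectra because $\chi_{0}^{j}$ is trivial on this subgroup. So the composite vanishes by adjunction. The dual of~$\rho_{j}$ is the lift required in~(ii).
\end{proof}

Choose a free $\Gamma$-CW complex~$L$ with an equivariant map $L\to LX$ that is a weak equivalence of spaces. Let $L^{(a)}\subset L$ be the preimage of the $a$-skeleton of~$L/\Gamma$.

\begin{corollary}\label{thm:transfer}
Let $W$ be a finite free $\Gamma$-CW complex with $\dim W/\Gamma\le jc+2j$. Then the product $W_{+}\wedge S^{-V_{j}}\to\Sph$ of the collapse map and the Euler map factors equivariantly through the collapse map $L^{(jc)}_{+}\to\Sph$.
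\end{corollary}

\begin{proof}
By Proposition~\ref{thm:approx} the map lifts to~$T_{j}$, and the cofibre of $L^{(jc)}_{+}\to T_{j}$ is $jc$-connected. The $\Gamma$-spectrum $W_{+}\wedge S^{-V_{j}}$ is built from finitely many free cells $\Gamma_{+}\wedge S^{n}$ with $n\le jc$. Any map from it to this cofibre is thus null.
\end{proof}

\section{Twisted Morava \texorpdfstring{$K$}{K}-theory}

For a $\Gamma$-spectrum~$M$ let $\EE(M)$ be the spectrum of maps $M_{h\Gamma}\to E$. It is a module over the $E_{\infty}$-ring $\RR=\EE(\Sph)$, and $\pi_{0}\RR=R$. We write $\RR/f$ for the cofibre of multiplication by~$f\in R$. Using the elements from Lemma~\ref{thm:level}\,(ii), we define a cohomology theory on $\Gamma$-spectra by
\begin{equation}
  K^{n}(M)=\pi_{-n}\bigl(\EE(M)\wedge_{\RR}\RR/\varphi_{1}\wedge_{\RR}\dots\wedge_{\RR}\RR/\varphi_{r}\bigr).
\end{equation}
For a $\Gamma$-space~$Y$ we let $I(Y)\subset R$ be the kernel of the unit map $R\to K^{0}(Y_{+})$.

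For a complex representation~$V$ with Euler class~$e(V)$, the Thom isomorphism is an equivalence of $\RR$-modules $\EE(M\wedge S^{-V})\simeq\EE(M)$. Under it the Euler map induces multiplication by~$e(V)$. Likewise, the unit sphere~$S(V)$ satisfies
\begin{equation}\label{eq:gysin}
  \EE(M\wedge S(V)_{+})\simeq\EE(M)\wedge_{\RR}\RR/e(V).
\end{equation}

\begin{lemma}\label{thm:upper}
The ring $R/I(L^{(a)})$ has at most $p^{b_{\le a}(L/\Gamma)}$ elements.
\end{lemma}

\begin{proof}
The group $K^{n}(\Gamma_{+})=\pi_{-n}\bigl(E/(p,u_{1},\dots,u_{r-1})\bigr)$ is $\Fp$ for even~$n$ and zero for odd~$n$. It is generated by the image of~$\pi_{-n}\RR$, so the corresponding local system on~$L/\Gamma$ is trivial. The Atiyah--Hirzebruch spectral sequence shows that the image of $K^{0}(L_{+})\to K^{0}(L^{(a)}_{+})$ has a filtration whose $n$-th quotient is a subquotient of~$H^{n}(L/\Gamma)$, where $0\le n\le a$. This image contains $R/I(L^{(a)})$.
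\end{proof}

For $\alpha=(\alpha_{0},\dots,\alpha_{r})\in\mathbb N^{r+1}$ consider the free $\Gamma$-manifold
\begin{equation}
  W_{\alpha}=\prod_{i=0}^{r}S\bigl(\chi_{i}^{\oplus(\alpha_{i}+1)}\bigr).
\end{equation}
Its orbit space is the product of a complex projective space and $r$ lens spaces, of total dimension~$2|\alpha|+r$.

\begin{lemma}\label{thm:lower}
Let $m\ge0$ be a real number. If $f\in I(W_{\alpha})$ for all~$\alpha$ with $|\alpha|\le m$, then $\ord f>m-2r\ord\eta$.
\end{lemma}

\begin{proof}
Fix $\alpha$ with $|\alpha|\le m$, and let $\mathbf t$ be the sequence $(t_{i}^{\alpha_{i}+1})_{0\le i\le r}$. We claim that $\eta^{2r}f\in(\mathbf t)$.

Since $\eta\,\varphi_{i}=0$, multiplication by~$\eta$ on~$\RR$ factors through~$\RR/\varphi_{i}$. Hence $\eta^{r}f$ maps to zero in $\pi_{0}\,\EE(W_{\alpha+})$. By~\eqref{eq:gysin}, the module $\EE(W_{\alpha+})$ is the product over~$\RR$ of the modules~$\RR/t_{i}^{\alpha_{i}+1}$. Its cell filtration gives a spectral sequence of $R$-modules whose second page is the Koszul homology $H_{s}(\mathbf t;\pi_{*}\RR)$, $0\le s\le r+1$.

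Multiplication by~$\eta$ on~$R$ factors through~$D$, on which $\mathbf t$ is a regular sequence. So $\eta$ annihilates the columns~$s>0$. The kernel of the edge map $R/(\mathbf t)\to\pi_{0}\,\EE(W_{\alpha+})$ is filtered by the images of the $r$ differentials $d^{2},\dots,d^{r+1}$ and is therefore annihilated by~$\eta^{r}$. This proves the claim.

Suppose that $\ord(\eta^{2r}f)\le m$. Choose a monomial~$t^{\alpha}$ occurring in the initial form of~$\eta^{2r}f$ in $\operatorname{gr}D=\Fp[t_{0},\dots,t_{r}]$. The corresponding sequence~$\mathbf t$ is regular in~$\operatorname{gr}D$, so it generates the ideal of initial forms of~$(\mathbf t)D$. No element of this monomial ideal involves~$t^{\alpha}$, contrary to the claim.
\end{proof}

\section{The growth of loop space homology}\label{sec:growth}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
By assumption, $\delta=c/2-N$ is positive. Let $j$ be large, set $a=jc$, and let $f\in I(L^{(a)})$. Corollary~\ref{thm:transfer} and the Thom isomorphism show that $e_{j}f\in I(W_{\alpha})$ whenever $2|\alpha|+r\le jc+2j$. From Lemmas~\ref{thm:lower} and~\ref{thm:level}\,(iii) we get
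\begin{equation}
  \ord f>\frac{jc+2j-r}{2}-2r\ord\eta-(1+N)j=\delta j-C,
\end{equation}
where $C$ does not depend on~$j$. Hence $R/I(L^{(a)})$ surjects onto~$D/\mm^{m}$ for $m=\lceil\delta j-C\rceil$. Counting elements and using Lemma~\ref{thm:upper}, we find
\begin{equation}\label{eq:lower}
  b_{\le a}(L/\Gamma)\ge\binom{m+r}{r+1}\ge\frac{(\delta j-C)^{r+1}}{(r+1)!}.
\end{equation}

On the other hand, there are homotopy fibrations
\begin{equation}
  (LX)_{G}\to L/\Gamma\to B\T\qquad\text{and}\qquad\Omega X\to(LX)_{G}\to X/G,
\end{equation}
and $\pi_{1}(X/G)=G$. Lemma~\ref{thm:serre} gives
\begin{equation}\label{eq:upper}
  b_{\le a}(L/\Gamma)\le(a/2+1)\,b(X/G)\,b_{\le a}(\Omega X).
\end{equation}
By \eqref{eq:lower} and~\eqref{eq:upper}, $b_{\le jc}(\Omega X)$ is bounded below by a positive multiple of~$j^{r}$ for large~$j$. The theorem follows because $b_{\le a}(\Omega X)$ is positive and increasing in~$a$.
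\end{proof}

\section{Commutative cochains}\label{sec:comm}

In this section and the next, $p$ is odd and spaces are simplicial sets. We use a simple variant of the forms of Cenkl--Porter~\cite{CP}.

The normalized cochains~$C^{*}(\Delta^{n})$, $n\ge0$, form a cochain complex of simplicial vector spaces. Let $\cT_{q}$ be its $q$-th graded symmetric power, taken separately for each~$n$. For a space~$Y$, let $\cA_{q}(Y)$ be the complex of simplicial maps $Y\to\cT_{q}$. Then
\begin{equation}
  \cA(Y)=\bigoplus_{q\ge0}\cA_{q}(Y)
\end{equation}
is a commutative differential graded algebra (cdga) with a second grading~$q$, which we call \emph{weight}. We have $\cA_{1}(Y)=C^{*}(Y)$ and write $z\in\cA_{1}(Y)$ for the unit cochain. Thus $\cA(\mathrm{pt})=\Fp[z]$.

\begin{lemma}\label{thm:forms}
Let $1\le q<p$.
\begin{enumroman}
\item Multiplication by~$z^{q-1}$ is a quasi-isomorphism $C^{*}(Y)\to\cA_{q}(Y)$. Under these identifications, products of total weight less than~$p$ induce the cup product.
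\item The functor~$\cA_{q}$ takes inclusions to surjections. If $G$ acts freely on~$Y$, then $\cA_{q}(Y)$ is a complex of injective $\Fp G$-modules with invariants~$\cA_{q}(Y/G)$.
\end{enumroman}
\end{lemma}

\begin{proof}
By the Dold--Kan correspondence, a contractible simplicial vector space represents a product of functors of the form~$C^{n}(-;U)$. In particular, it is an injective object. Each $C^{n}(\Delta^{\bullet})$ is contractible, and $\cT_{q}$ is a retract of~$C^{*}(\Delta^{\bullet})^{\otimes q}$ since $q<p$. So all terms of~$\cT_{q}$ are contractible, which gives~(ii).

It also follows that $C^{*}(\Delta^{\bullet})^{\otimes q}$ and~$\cT_{q}$ are injective resolutions of the constant simplicial vector space~$\Fp$. Hence $z^{q-1}\colon\cT_{1}\to\cT_{q}$ is a homotopy equivalence, and the maps $\xi\otimes\xi'\mapsto\xi\xi'$ and $\xi\otimes\xi'\mapsto z(\xi\cup\xi')$ to~$\cT_{2}$ are homotopic. This proves~(i).
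\end{proof}

Write $H^{*}(BG)=P\otimes\Lambda(s_{1},\dots,s_{r})$, where $P$ is the polynomial algebra on the Bocksteins of the degree-one classes~$s_{i}$. We lift the projection onto~$P$ to the cochain level in low weights. The use of eigenvalues for this purpose is familiar from formality proofs, compare~\cite{CH}.

\begin{lemma}\label{thm:base}
Let $Q\ge1$ be an integer with $(r+2)Q<2p$. There are a weight-graded cdga~$\Theta$ with $\Theta_{0}=\Fp$, a morphism $\Theta\to\cA(BG)$ having $z$ in its image, and a chain map $\epsilon\colon\Theta_{\le Q}\to P$ such that
\begin{enumroman}
\item $\Theta_{q}\to\cA_{q}(BG)$ is a quasi-isomorphism for $1\le q\le Q$,
\item $\epsilon$ is unital and multiplicative on products of total weight~$\le Q$, and it maps the cocycles in~$\Theta_{Q}$ onto~$P$.
\end{enumroman}
\end{lemma}

\begin{proof}
The group~$\Fp^{\times}$ acts on~$G$ by scalars, hence on~$\cA(BG)$. For $j\in\Z$ let $\cA_{q}^{n}[j]\subset\cA_{q}^{n}(BG)$ be the eigenspace for the $j$-th power of the character of~$H^{1}(BG)$. The external direct sum~$\tilde\cA$ of these spaces over all $q$, $n$ and~$j\in\Z$ is a cdga mapping to~$\cA(BG)$. The grading $\sigma=2j-n$ on~$\tilde\cA$ is additive on products, and the differential lowers it by~$1$.

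Let $1\le q<p$ and $0\le\sigma<2(p-1)$. Since $r<2(p-1)$, the cohomology of~$\tilde\cA_{q}$ in grading~$\sigma$ is $P\otimes\Lambda^{\sigma}(s_{1},\dots,s_{r})$.

Set $\Theta_{0}=\Fp$. For $q\ge1$ let $\Theta_{q}\subset\tilde\cA_{q}$ be spanned by the cocycles with $\sigma=0$, all elements with $0<\sigma\le(r+2)q-2$, and a graded complement to the cocycles with $\sigma=(r+2)q-1$. This is a subcomplex whose cohomology is that of~$\tilde\cA_{q}$ in the range $0\le\sigma\le(r+2)q-2$. For $q,q'\ge1$, a product of elements of $\Theta_{q}$ and~$\Theta_{q'}$ has $\sigma\le(r+2)(q+q')-2$. Hence $\Theta$ is a subalgebra, and it contains~$z$. Part~(i) holds because
\begin{equation}
  r\le(r+2)q-2<2(p-1)\qquad\text{for $1\le q\le Q$.}
\end{equation}
Finally, let $\epsilon$ vanish for $\sigma>0$ and send a cocycle with $\sigma=0$ to its class in~$P$. Lemma~\ref{thm:forms}\,(i) gives~(ii).
\end{proof}

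\section{A model for the Borel construction}\label{sec:model}

Let $X$ be a $G$-space whose cohomology algebra is that of $S^{n_{1}}\times\dots\times S^{n_{k}}$, where $1\le n_{1}\le\dots\le n_{k}$ and $k<p$.

\begin{lemma}\label{thm:generators}
There are generators $x_{i}\in H^{n_{i}}(X)$ with $x_{i}^{2}=0$ such that $gx_{i}-x_{i}$ lies in the subalgebra generated by $x_{1},\dots,x_{i-1}$ for all $g\in G$ and all~$i$.
\end{lemma}

\begin{proof}
Let $J=H^{>0}(X)$, and let $U$ be the part of~$J/J^{2}$ in a given degree. If this degree is odd, choose a basis of~$U$ in which the $p$-group~$G$ acts unitriangularly, and lift it.

In even degree we keep the standard generators. Their multiples are the only elements of~$U$ whose square vanishes in~$J^{2}/J^{3}$. So $G$ permutes the lines spanned by them. There are fewer than~$p$ such lines, whence $G$ acts trivially on~$U$.
\end{proof}

For $I\subset\{1,\dots,k\}$ we write $n_{I}=\sum_{i\in I}n_{i}$, and similarly for other sequences. Integers $w_{1},\dots,w_{k}$ are \emph{admissible} if
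\begin{align}
  \label{eq:W1} w_{I}&<w_{i} &&\text{whenever $I\subset\{1,\dots,i-1\}$ and $n_{I}\le n_{i}$,}\\
  \label{eq:W2} w_{I}&<2w_{i} &&\text{whenever $n_{i}$ is even and $n_{I}<2n_{i}$.}
\end{align}
Note that \eqref{eq:W1} implies $0<w_{1}<\dots<w_{k}$.

\begin{lemma}\label{thm:weights}
There are admissible integers with $w_{k}\le(k+3)^{k/2}$. If all $n_{i}$ are odd, then the integers $w_{i}=2^{i-1}$ are admissible.
\end{lemma}

\begin{proof}
The second claim is clear. The real numbers $w_{i}=n_{i}-\frac12+\frac{i}{5k}$ satisfy \eqref{eq:W1} and~\eqref{eq:W2}. After scaling, they lie in the polyhedron where each right-hand side exceeds the left-hand side by at least~$1$. This polyhedron is contained in the positive orthant, so it has a vertex. The vertex solves a system $Bw=(1,\dots,1)$ with an invertible integer matrix~$B$, and its multiple by~$|\det B|$ is admissible. By Cramer's rule, the entries of this multiple are, up to sign, determinants of matrices whose rows have squared length at most $4+(k-1)$. Hadamard's inequality completes the proof.
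\end{proof}

Fix admissible integers~$w_{i}$. Let $V$ have as basis the symbols~$x_{i}$, of degree~$n_{i}$ and weight~$w_{i}$, together with symbols~$y_{i}$ of degree~$2n_{i}-1$ and weight~$2w_{i}$ for all even~$n_{i}$. The free commutative algebra~$\Lambda V$ has the differential $\bar dx_{i}=0$, $\bar dy_{i}=x_{i}^{2}$. Assume that $Q$ is an integer such that
\begin{equation}\label{eq:Q}
  Q>w_{1}+\dots+w_{k},\qquad Q\ge2w_{i}\ \text{for even $n_{i}$},\qquad(r+2)Q<2p.
\end{equation}
With $\Theta$ as in Lemma~\ref{thm:base} we set $M=\Theta\otimes\Lambda V$ and $M^{+}=\Theta_{>0}\otimes\Lambda V$. Subscripts continue to indicate weights.

\begin{proposition}\label{thm:model}
The differential of~$\Theta$ extends to a weight-preserving differential on the algebra~$M$ such that $dv-\bar dv\in M^{+}$ for all $v\in V$ and $H^{*}(M_{Q}^{+})\cong H^{*}(X_{G})$.
\end{proposition}

\begin{proof}
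Order the basis of~$V$ by degree. Within each degree, put the~$x_{i}$ before the~$y_{i}$ and otherwise order by index. Adjoining one basis element at a time, we construct $d$ together with a morphism $\psi\colon M\to\cA(X_{G})$ of weight-graded cdgas under~$\Theta$, subject to two conditions. Firstly, $dv-\bar dv$ lies in~$M^{+}$ and is killed by the map induced by $\Theta\to\cA(\mathrm{pt})$. Secondly, $\psi(x_{i})$ restricts to a cocycle on the fibre~$X$ that represents the class~$x_{i}$ from Lemma~\ref{thm:generators}.

Assume that this has been done for the span~$V'$ of an initial segment, and let $M'=\Theta\otimes\Lambda V'$. For $1\le q\le Q$, restriction to the fibre turns
\begin{equation}
  \psi\colon M'^{+}_{q}\to\cA_{q}(X_{G})\qquad\text{into}\qquad\bar\psi\colon\bigl((\Lambda V')_{<q},\bar d\,\bigr)\to\cA_{q}(X),
\end{equation}
where we suppress powers of~$z$. Let $Z$ and~$\bar Z$ be the mapping fibres of these two maps. So $Z^{n}$ consists of the pairs~$(\mu,\xi)$ of degrees $n$ and~$n-1$, and $d(\mu,\xi)=(d\mu,\psi\mu-d\xi)$. The restriction $Z\to\bar Z$ is surjective. We claim:
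\begin{equation}\label{eq:descent}
  \text{If $H^{l}(\bar Z)=0$ for $l<n$, then $H^{n}(Z)\cong H^{n}(\bar Z)^{G}$.}
\end{equation}

To see this, and to define the $G$-action, consider the mapping fibre~$\tilde Z$ of the induced map
\begin{equation}
  \bigl(\cA_{>0}(EG)\otimes\Lambda V'\bigr)_{q}\to\cA_{q}(EG\times X).
\end{equation}
By Lemma~\ref{thm:forms} it is a bounded-below complex of injective $\Fp G$-modules. Filter the source by the weight in~$\Lambda V'$. On the associated graded complex the differential is the tensor product of that of~$\cA(EG)$ and~$\bar d$, and similarly for~$M'$. Lemmas \ref{thm:forms} and~\ref{thm:base} thus show that $\tilde Z\to\bar Z$ and $Z\to\tilde Z^{G}$ are quasi-isomorphisms. This implies~\eqref{eq:descent}.

A basis of~$H^{*}(\Lambda V')$ is given by the monomials in the $x_{i}\in V'$ that are not divisible by~$x_{i}^{2}$ for any $y_{i}\in V'$. The map~$\bar\psi$ sends those of weight less than~$q$ to the corresponding products in~$H^{*}(X)$.

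Suppose that the next basis element is~$x_{i}$, and take $q=w_{i}$. All basis monomials of degree~$\le n_{i}$ are square-free, and they have weight less than~$q$ by~\eqref{eq:W1}. Hence $H^{*}(\bar\psi)$ is bijective below degree~$n_{i}$ and injective in degree~$n_{i}$, so that $H^{l}(\bar Z)=0$ for $l\le n_{i}$. By Lemma~\ref{thm:generators}, the class of~$x_{i}$ in the cokernel of~$H^{n_{i}}(\bar\psi)$ is invariant. If $\bar\xi\in\cA_{q}(X)$ represents~$x_{i}$, then by~\eqref{eq:descent} and the surjectivity of $Z\to\bar Z$ the cocycle~$(0,\bar\xi)$ lifts to a cocycle~$(\mu,\xi)$ in~$Z$. We set $dx_{i}=\mu$ and $\psi(x_{i})=\xi$.

Suppose that the next basis element is~$y_{i}$, and take $q=2w_{i}$. By~\eqref{eq:W2}, $H^{*}(\bar\psi)$ is bijective below degree~$2n_{i}$. In degree~$2n_{i}$, the only basis monomials that are not square-free are squares~$x_{l}^{2}$ with $l\ge i$, and these have weight~$\ge q$. So $H^{2n_{i}}(\bar\psi)$ is injective, and $H^{l}(\bar Z)=0$ for $l\le2n_{i}$.

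The pair $\bigl(d(x_{i}^{2}),\psi(x_{i}^{2})\bigr)$ is a cocycle of degree~$2n_{i}+1$ in~$Z$. Since $x_{i}^{2}=0$ in~$H^{*}(X)$, its restriction is the coboundary of some~$(0,\bar\xi)$. By~\eqref{eq:descent} it is itself the coboundary of some~$(\mu,\xi)$. Because $H^{2n_{i}}(\bar Z)=0$, we can change $(\mu,\xi)$ by a coboundary so that it restricts to~$(0,\bar\xi)$. We set $dy_{i}=x_{i}^{2}-\mu$ and $\psi(y_{i})=-\xi$. This completes the construction.

Finally, take $V'=V$ and $q=Q$. Then $\bar\psi$ is a quasi-isomorphism by~\eqref{eq:Q}, hence so is~$\psi$ by~\eqref{eq:descent}.
\end{proof}

\section{The main result}

\begin{theorem}\label{thm:main}
Let $X$ be a free $G$-complex, and let $Y=S^{n_{1}}\times\dots\times S^{n_{k}}$, where $k\ge1$ and all $n_{i}\ge1$.
\begin{enumroman}
\item If $X\simeq Y$ and $n_{i}\ge2(1+p+\dots+p^{k})+2$ for all~$i$, then $r\le k$.
\item If $H^{*}(X;\Fp)\cong H^{*}(Y;\Fp)$ as graded algebras and $p\ge(k+3)^{k/2+2}$, then $r$ is at most the number of odd~$n_{i}$. If all $n_{i}$ are odd, then $p>(k+3)\,2^{k-1}$ is sufficient.
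\end{enumroman}
\end{theorem}

This contains Theorem~\ref{thm:intro} since $2(1+p+\dots+p^{k})+2\le4p^{k}$.

\begin{proof}
(i) If $r>k$, we may pass to a subgroup and assume $r=k+1$. Then Theorem~\ref{thm:growth} applies with $c=\min_{i}n_{i}-1$. But the Poincar\'e series of~$\Omega X$ is $\prod_{i}(1-t^{n_{i}-1})^{-1}$, so that $b_{\le a}(\Omega X)\le(a+1)^{k}$. This is a contradiction for large~$a$.

(ii) Let $l$ be the number of even~$n_{i}$. By passing to a subgroup we may assume $r\le k+1$. Choose admissible integers as in Lemma~\ref{thm:weights}. Set $Q=(k+1)w_{k}$ in the general case and $Q=2^{k}$ in the odd case. The hypothesis on~$p$ gives~\eqref{eq:Q}, so Proposition~\ref{thm:model} applies.

Let $P'$ be the polynomial ring over~$P$ on the $l$ even generators~$x_{i}$. Extend $\epsilon$ to a map $M_{\le Q}\to P'$, multiplicative in total weight~$\le Q$, by sending the odd generators to zero. There are exactly $k$ odd basis elements~$v$ of~$V$. Let $B$ be the quotient of~$P'$ by the corresponding $k$ elements~$\epsilon(dv)$, which are homogeneous of positive degree. For even~$v$ we have $\epsilon(dv)=0$ by parity. By the Leibniz rule, $\epsilon\colon M_{Q}\to B$ therefore vanishes on coboundaries.

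Every element of~$P$ is the image of a cocycle in $\Theta_{Q}\subset M_{Q}^{+}$. Above the dimension of~$X$, such a cocycle is a coboundary because $H^{*}(M_{Q}^{+})\cong H^{*}(X/G)$. Hence the image of~$P$ in~$B$ is finite-dimensional. Moreover, $\epsilon(dy_{i})$ is $x_{i}^{2}$ plus a $P$-linear combination of monomials of lower weight. So $B$ is generated over~$P$ by the square-free monomials, and it is finite-dimensional, too.

We have found a finite-dimensional quotient of a polynomial ring in $r+l$ variables by $k$ homogeneous elements of positive degree. Krull's height theorem gives $r+l\le k$, as claimed.
\end{proof}

\end{document}
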